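\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{cor*}{Corollary}
\newcommand{\boH}{\mathcal{H}}
\newcommand{\boK}{\mathcal{K}}
\newcommand{\boN}{\mathcal{N}}
\newcommand{\boO}{\mathcal{O}}
\newcommand{\boW}{\mathcal{W}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\gm}{\mathfrak{m}}
\newcommand{\gn}{\mathfrak{n}}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\id}{Id}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}
\title{Unique ergodicity and spectral gap in TQFT via skein theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
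\maketitle

\begin{abstract}
March\'e and Narimannejad proved that the normalized traces of curve operators in $SU(2)$-TQFT converge to integrals over the character variety. We prove that the trace can be replaced by any sequence of states which is asymptotically invariant under the mapping class group. In genus at least $2$, we deduce that mapping classes and curve operators together have a spectral gap which is uniform in the level. The mapping class group alone has such a gap as soon as the surface carries marked points with fixed colors. As a corollary, the action of the mapping class group on the $SU(2)$-character variety has a spectral gap.
\end{abstract}

\section{Introduction}

The $SU(2)$ topological quantum field theory attaches to a surface a sequence of finite dimensional Hilbert spaces $V_r$ on which the mapping class group acts projectively. These spaces quantize the moduli space of flat connections, with $1/r$ in the role of the Planck constant, and one would like to know how much of the classical dynamics governs them when $r$ is large. We study this question with the skein construction of \cite{BHMV}.

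Let us describe the objects involved. Let $\Sigma$ be a closed oriented surface of genus $g\ge1$ with $\ell\ge0$ marked points. The points carry positive colors $c_1,\dots,c_\ell$, which have even sum and do not depend on $r$. We write $\Sigma^\circ$ for their complement and $\Gamma$ for the group of mapping classes fixing each of them. Let $V_r$ be the space associated to these data in \cite{BHMV} for $p=2r$ and $A=-e^{i\pi/2r}$. The group $\Gamma$ acts unitarily by conjugation on $\End(V_r)$, endowed with the product $\langle B,B'\rangle=\tr(BB'^*)$, and on its traceless part $\End_0(V_r)$. We denote this action by $B\mapsto hB$.

On the classical side, let $X=\hom(\pi_1\Sigma,SU(2))/SU(2)$ and let $\lambda$ be its symplectic volume, normalized to have mass $1$. A linear combination $f$ of multicurves of $\Sigma^\circ$ defines both a function on $X$ and an operator $T_f\in\End(V_r)$. The main theorem of \cite{MN}, where $T_f$ is called $\varphi_p(f)$, states that for $\ell=0$
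\begin{equation}\label{MN}
\lim_{r\to\infty}\frac{1}{\dim V_r}\langle T_f,T_{f'}\rangle=\int_X f\overline{f'}\,d\lambda .
\end{equation}
Hence $\End(V_r)$ converges to $L^2(X)$ in the Fell topology. This describes the neighborhood of one vector of $\End(V_r)$, the identity. We show that the same limit appears around every almost invariant vector.

\begin{thmA}
Let $g\ge1$, and let $B_r\in\End(V_r)$ be unit vectors such that $\|hB_r-B_r\|\to0$ for every $h$ in a finite index subgroup of $\Gamma$. Then for all $f,f'$,
$$\lim_{r\to\infty}\langle T_fB_r,T_{f'}B_r\rangle=\int_X f\overline{f'}\,d\lambda .$$
\end{thmA}

Formula \eqref{MN} is the case where $B_r$ is scalar. One may also take the normalized projector onto any invariant or almost invariant subspace, however small its dimension. This is a quantum unique ergodicity statement, although the classical action is not uniquely ergodic: it has finite orbits, and it preserves the Haar measure on abelian characters. The theorem says that no such measure comes from almost invariant states.

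Fell convergence does not prevent $\End_0(V_r)$ from having almost invariant vectors which escape from the limit. The next two results restrict this possibility. We fix a finite generating set $S$ of $\Gamma$ and the curves $\gamma_1,\dots,\gamma_N$ of Section~\ref{traces}, whose traces generate the character ring of $\Sigma$.

\begin{thmB}
Let $g\ge2$. There are constants $C$ and $r_0$ such that for all $r\ge r_0$, all unitary representations $\boK$ of $\Gamma$ and all $B\in\End_0(V_r)\otimes\boK$,
$$\|B\|\le C\Big(\sum_{h\in S}\|hB-B\|+\sum_{i=1}^N\|[T_{\gamma_i},B]\|\Big).$$
\end{thmB}

\begin{thmC}
Let $g\ge2$ and $\ell\ge1$. There is a constant $C$ such that for all $r$ and all $B\in\End(V_r)$ orthogonal to the $\Gamma$-invariant endomorphisms,
$$\|B\|\le C\sum_{h\in S}\|hB-B\|.$$
\end{thmC}

Together with \eqref{MN}, Theorem B gives a purely classical statement.

\begin{cor*}
Let $g\ge2$. No finite index subgroup of the mapping class group has almost invariant vectors in the space $L^2_0(X)$ of functions of mean zero.
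\end{cor*}

\begin{proof}
Take $\ell=0$. Let $f$ be a combination of multicurves with coefficients in $\boK$ and mean zero. Apply Theorem B to the traceless part of $T_f/\sqrt{\dim V_r}$. The commutator of two curve operators has operator norm $O(1/r)$, so by \eqref{MN} we get in the limit $\|f\|\le C\sum_{h\in S}\|hf-f\|$. Such functions are dense in $L^2_0(X)\otimes\boK$. For a subgroup $\Gamma'$ of finite index, take $\boK=\ell^2(\Gamma/\Gamma')$: the tensor product is then induced from $\Gamma'$, and it would inherit almost invariant vectors.
\end{proof}

The Corollary also shows that Fell convergence cannot be upgraded to convergence of norms on the group algebra, see Proposition~\ref{notstrong}.

\subsection{Plan of the proof of the theorems}

A sequence $(B_r)$ as in Theorem A defines an invariant measure $\mu$ on $X$. It is enough to show that $\mu$ charges neither the reducible characters nor the characters for which a non-separating curve has finite order.

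Suppose that $\mu$ charges such a locus $Y$. We compare the distance from $B_r$ to $Y$ with the Planck scale. If it is much larger, the direction in which $B_r$ approaches $Y$ is a classical observable. We then get an invariant measure on the projectivized normal bundle, which is impossible because Dehn twists shear this bundle. Otherwise, the same shears force $B_r$ to concentrate on $Y$ below the Planck scale, which contradicts the uncertainty principle. Only the first order in $1/r$ of the skein product enters this dichotomy, so it applies at the singular points of $X$ as well.

For Theorem B, we apply the dichotomy to the diagonal of $X\times X$. It shows that an almost invariant $B_r$ whose commutators with curve operators are $o(1)$ can be corrected so that they become $o(1/r)$. A discrete Poincar\'e inequality on the set of colorings then shows that $B_r$ is almost scalar. For Theorem C, the point-pushing maps take over the role of curve operators.

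\subsection{Remarks and perspectives}

This work starts from the last question of \cite{MN}, which asks for a stronger convergence. Formula \eqref{MN} has been reinterpreted with Toeplitz operators in \cite{And}, extended to other roots of unity and to links in $\Sigma\times S^1$ in \cite{Mar,MS}, and refined into a symbol calculus in \cite{MP,Det}. The closest result to Theorem A is the quantum ergodic theorem of Korinman \cite{Kor}. It concerns exactly invariant subspaces, and it allows exceptions of negligible total dimension.

The question of a uniform gap comes from property (T). Freedman and Krushkal \cite{FK} showed that there is none for marked spheres, and they studied the torus. The first version of \cite{And2} proposes almost invariant vectors concentrated on finite orbits, for a point colored $r-2$. That color is not covered here, but for fixed colors Theorem A excludes such vectors. Density results at individual levels, such as \cite{DGS}, give no uniformity. Theorem B is a higher genus analogue of the quantum Margulis expanders of \cite{GE}. The Corollary strengthens Goldman's ergodicity theorem \cite{Gol}. For related spectral gaps on closed smooth manifolds, see \cite{DD}. We do not know of an earlier proof of any of the four statements above in genus $g\ge2$.

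Several ideas are borrowed. Invariant measures on projective spaces are the classical tool for relative property (T), see \cite{Bur,IS}. Our construction of such measures imitates microlocal defect measures \cite{Ger} and uses a commutator estimate of Nelson \cite{Nel}. The argument at the Planck scale is a form of the Mautner phenomenon. The last step of Theorem A is the argument of \cite{GX}, and point-pushing operators in TQFT were studied in \cite{KS,MS}.

We leave the following questions open.
\begin{itemize}
\item[-] Does Theorem C hold for $\ell=0$? This would follow from property (T) for $\Gamma$. In this case we only prove Theorems A and B.
\item[-] What happens when the colors grow with $r$?
\item[-] Our proofs are by contradiction. Can one make the constants explicit?
\end{itemize}

\section{Review of TQFT}

We set $\hbar=\pi/r$, so that $A=-e^{i\hbar/2}$. For operators, $O(\cdot)$ refers to the operator norm. The letters $C$ and $\delta$ denote positive constants independent of $r$. Curves are simple and closed, and $t_a$ is the Dehn twist along $a$.

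Let $\boO$ be the real vector space spanned by the multicurves of $\Sigma^\circ$. We include a sign $-1$ for each component. With this convention, a curve $\gamma$ stands for the function
$$\gamma(x)=\tr\varrho_x(\gamma)=2\cos\theta_\gamma(x),\qquad \theta_\gamma(x)\in[0,\pi],$$
where $\varrho_x$ is a representation with character $x\in X$.

\subsection{Curve operators in a basis}

A pants decomposition of $\Sigma^\circ$ by curves $C_e$ has a dual graph, with one leg for each marked point. (For the unmarked torus, we add a leg with the trivial color.) We shift all colors by one. Thus a coloring $n$ gives to each edge an integer $n_e\in\{1,\dots,r-1\}$, equal to $c_i+1$ on the $i$-th leg, in such a way that at each vertex
\begin{equation}\label{adm}
\tfrac{-n_1+n_2+n_3}2,\quad \tfrac{n_1-n_2+n_3}2,\quad \tfrac{n_1+n_2-n_3}2,\quad r-\tfrac{n_1+n_2+n_3}2\quad\in\ \tfrac12+\Z_{\ge0}.
\end{equation}
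By \cite{BHMV}, the colorings index an orthogonal basis of $V_r$. The sign of the norm of a basis vector depends only on the colors of the legs, so the form is definite, and we take the basis orthonormal. The operator $T_{C_e}$ is diagonal with entries $2\cos(\hbar n_e)$. Up to a scalar and to the choice of a direction, the twist along $C_e$ is diagonal with entries $e^{i\hbar n_e^2/2}$. A curve meeting $C_e$ in $k$ points changes $n_e$ by integers congruent to $k$ modulo $2$.

Let $Z$ be an embedded cycle of the graph, and let $b$ be a curve which meets $C_e$ once for $e\in Z$ and misses the other $C_e$. The fusion rules \cite{MV} give $T_b=\sum_{\epsilon\in\{\pm1\}^Z}T_\epsilon$, where $T_\epsilon$ sends the basis vector $n$ to $T_\epsilon(n)$ times the basis vector $n+\epsilon$. When $n$ and $n+\epsilon$ are both colorings,
\begin{equation}\label{cycle}
|T_\epsilon(n)|^2=\frac{\prod\frac12\big|\cos\hbar(\epsilon_en_e+\epsilon_{e'}n_{e'}+1)-\cos\hbar n_{e''}\big|}{\prod_{e\in Z}\sin(\hbar n_e)\,\sin\hbar(n_e+\epsilon_e)} .
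\end{equation}
The upper product runs over the vertices of $Z$. At such a vertex, $e$ and $e'$ are the edges of $Z$ and $e''$ is the third edge; the factor comes from the $6j$-symbol with one fundamental color. If $Z$ is a loop, the denominator equals $\frac12(\cos\hbar-\cos\hbar(2\epsilon n_e+1))$, and \eqref{adm} gives $|T_\epsilon(n)|\le1$.

\subsection{Kauffman bracket and trace functions}\label{traces}

The skein product at $A=-1$ makes $\boO$ the real character ring of $\Sigma^\circ$ \cite{Bul,PS}. The map $f\mapsto T_f$ is $\Gamma$-equivariant, and each $T_f$ is self-adjoint and bounded independently of $r$. The structure constants of the skein algebra lie in $\Z[A^{\pm1}]$, and reversing a product inverts $A$. Expanding at $A=-1$, we get
\begin{equation}\label{product}
T_fT_{f'}=T_{ff'}+\tfrac{i\hbar}2T_{\{f,f'\}}+O(\hbar^2),
\end{equation}
where $\{\cdot,\cdot\}$ is a Poisson bracket on $\boO$. It is a non-zero multiple of the Goldman bracket \cite{BFK}.

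Let $\overline\boO$ be the corresponding ring for the unmarked surface. Sliding a curve across the $i$-th point changes its operator by $O(\hbar)$, since the two curves are disjoint and their colors differ by at most $c_i$. Hence
\begin{equation}\label{kernel}
T_f=O(\hbar)\quad\text{for all } f\in\ker(\boO\to\overline\boO).
\end{equation}

Suppose that $a$ and $b$ meet once, and set $b_k=t_a^kb$. The Kauffman relation gives
\begin{equation}\label{rec}
ab_k=b_{k+1}+b_{k-1},\qquad \{a,b_k\}=\pm(b_{k+1}-b_{k-1}),
\end{equation}
with a sign which depends only on conventions. At a point of $X$, the bounded sequence $b_k(x)$ therefore has the form $\mathrm{Re}(\zeta e^{ik\theta_a(x)})$. Differentiating the first relation, we see that the forms $\omega_k=b_k\,db_{k+1}-b_{k+1}\,db_k$ satisfy
\begin{equation}\label{wronski}
\omega_k-\omega_{k-1}=b_k^2\,da .
\end{equation}

Let $A_1,\dots,A_{2g}$ be standard generators of $\pi_1\Sigma$. By \cite[Section 2]{GX}, the products $A_{i_1}\cdots A_{i_k}$ with $i_1<\dots<i_k$ and $1\le k\le3$ are represented by simple curves, and these curves generate $\overline\boO$. We call them $\gamma_1,\dots,\gamma_N$. They are non-separating, and by construction each of them meets the curve $A_1$ at most once.

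The group $H^1(\Sigma,\pm1)$ acts on $X$ by multiplication. We write $w_a$ for the class dual to a curve $a$.

\begin{lem}\label{bad}
Let $a$ be non-separating, and suppose that $b(x)=0$ for all curves $b$ meeting $a$ once. Then $w_ax=x$ and $\varrho_x(a)=\pm1$.
\end{lem}

\begin{proof}
We can assume that $a=A_1$. Each $\gamma_i$ either misses $a$ or vanishes at $x$, so $w_ax=x$. Hence some element of $SU(2)$ anticommutes with $\varrho_x(A_2)$ and commutes with the other $\varrho_x(A_i)$. These lie in a circle subgroup, on which $\varrho_x(A_2)$ acts by inversion. The surface relation becomes $\varrho_x(A_1)^2=1$.
\end{proof}

\section{Convergence of almost invariant states}

\subsection{Settings}

Fix a sequence of levels $r\to\infty$, a free ultrafilter on it, and unitary representations $\boK_r$ of $\Gamma$. Limits in $r$, and the symbol $o(\cdot)$, are taken along the ultrafilter. Set $\boH_r=\End(V_r)\otimes\boK_r$. Let $\boH$ be the ultraproduct of these spaces, that is the Hilbert space of bounded sequences modulo those which tend to $0$. It is a unitary representation of $\Gamma$.

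By an \emph{operator} we mean a sequence of bounded operators on the spaces $\boH_r$. We call it \emph{bounded} if it is so uniformly in $r$, and it then acts on $\boH$. Let $L_f$ and $R_f$ be the left and right multiplications by $T_f$. By \eqref{product} and \eqref{kernel}, they define two commuting representations of $\overline\boO$ on $\boH$ by self-adjoint operators.

\begin{lem}
The joint spectrum of $L$ and $R$ is contained in $X\times X$.
\end{lem}

\begin{proof}
A point $x$ of the spectrum of $L$ or $R$ is an $SL(2,\C)$-character with real values. Given $\alpha\in\pi_1\Sigma$, create two points with the fundamental color, push one of them along $\alpha$, and annihilate them. This describes a knot in $\Sigma^\circ\times[0,1]$ homotopic to $\alpha$. The push is unitary, and the creation and the annihilation have norm $\sqrt{2\cos\hbar}$. So the operator of the knot has norm at most $2$. It equals $-T_{\tr\alpha}+O(\hbar)$, hence $|x(\alpha)|\le2$. A semisimple representation with all traces in $[-2,2]$ is conjugate into $SU(2)$.
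\end{proof}

Thus bounded Borel functions on $X\times X$ act on $\boH$, compatibly with $\Gamma$. Each $v\in\boH$ has a spectral measure $\nu_v$ on $X\times X$, whose first marginal we denote by $\mu_v$. Functions on $X$ act through $L$. Theorem A is a consequence of the following statement, since the ultrafilter is arbitrary.

\begin{thm}\label{principal}
If a unit vector $v\in\boH$ is fixed by some non-zero power of each Dehn twist, then $\mu_v=\lambda$.
\end{thm}

\subsection{The defect measure}\label{defect}

Let $G\subset\Gamma$ be a subgroup and $I\subset\boO$ a $G$-stable subspace. Let $f\mapsto D_f$ be a $G$-equivariant linear map from $I$ to self-adjoint operators, in general not bounded. Choose $f_1,\dots,f_s\in I$ and set
$$D_i=D_{f_i},\qquad \Delta=\sum_iD_i^2,\qquad J=(1+\Delta)^{-1},\qquad \|u\|_k=\|(1+\Delta)^{k/2}u\|.$$
We write $Y:k\to l$ if $\|Yu\|_l\le C\|u\|_k$ for all $r$ and all $u\in\boH_r$. We assume that for all $f,f'\in I$ and $q\in\boO$,
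\begin{equation}\label{H}
D_f:1\to0,\qquad [D_f,D_{f'}]:1\to0,\qquad [D_f,L_q]\text{ and }[D_f,R_q]\text{ are bounded}.
\end{equation}
A sequence $u=(u_r)$ is \emph{regular} if $\|u_r\|_1$ is bounded. Then $D_fu$ is a bounded sequence, so it defines a vector of $\boH$. The classes of regular sequences form the range of $J^{1/2}$. Let $\boH_0$ be its closure and $\boH_\infty=\ker J$ its orthogonal complement. By \eqref{H}, the elements of $G$ and the operators $L_q,R_q$ preserve regular sequences. Hence they preserve $\boH_0$ and $\boH_\infty$.

\begin{prop}\label{measure}
Let $v\in\boH_\infty$ be a $G$-invariant unit vector. There is a $G$-invariant probability measure on the set of triples $(x,y,[\xi])\in X\times X\times\mathbb P(I^*)$ which projects to $\nu_v$ and has the following property. If an operator $\sum_jL_{q_j}R_{q'_j}D_{f'_j}$ is bounded, then $\sum_jq_j(x)q'_j(y)\xi(f'_j)=0$ almost everywhere.
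\end{prop}

\begin{proof}
By duality, $D_f$ and $[D_f,D_{f'}]$ also map $0\to-1$. Hence $[\Delta,D_f]:1\to-1$. It follows that
$$\sum_{i,j}\|D_iD_ju\|^2=\|\Delta u\|^2+\sum_j\langle[\Delta,D_j]u,D_ju\rangle\le\|u\|_2^2+C\|u\|_1\sum_j\|D_ju\|_1 ,$$
so $D_j:2\to1$. Writing $D_iD_f=D_fD_i+[D_i,D_f]$, we get $D_f:2\to1$, and by duality $D_f:-1\to-2$. Consequently each $h\in G$ maps $k\to k$ for $k=0,\pm1,\pm2$. The operator $J_h=hJh^{-1}$ then maps $k\to k+2$ for $k=-2,-1,0$. Finally $[J,D_f]=-J[\Delta,D_f]J$ maps $-1\to1$, and by conjugation so does $[J_h,D_f]$.

The operator $D_fJ_hD_{f'}$ and its adjoint map $0\to0$ and $1\to1$. So it restricts to an operator $P_h(f,f')$ on $\boH_\infty$. We write $P$ for $P_1$. An operator $-1\to0$ vanishes on $\boH_\infty$, and an operator $0\to1$ has its range in $\boH_0$. Both kinds can be neglected when we compute on $\boH_\infty$, and we obtain four rules.
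\begin{itemize}
\item[-] $P_h(f,f')=P_h(f',f)$, since $D_f[J_h,D_{f'}]$ and $[D_f,D_{f'}]J_h$ map $-1\to0$. In particular $P_h(f,f')$ is self-adjoint.
\item[-] $\sum_iP(f_i,f_i)=1$, for the same reason and because $\Delta J=1-J$.
\item[-] $P_h(f,f')P(f'',f''')$ is symmetric in its four arguments. Indeed, the operator $D_fJ_h[D_{f'},D_{f''}]JD_{f'''}$ maps $-1\to0$.
\item[-] $P(f,f')$ commutes with $L_q$ and $R_q$. Indeed, expand the commutator with $[J,L_q]=-J[\Delta,L_q]J$. Each term is a bounded operator multiplied on the right by $JD_{f'}:-1\to0$, or on the left by $D_fJ:0\to1$.
\end{itemize}
So the operators $P(f,f')$, $L_q$, $R_q$ generate a separable commutative $C^*$-algebra $\mathcal A$ on $\boH_\infty$. A character of $\mathcal A$ gives a point $(x,y)$ and a symmetric bilinear form on $I$. By the second and third rules, this form is $\xi\otimes\xi$ for a non-zero $\xi\in I^*$, unique up to sign.

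Set $n_h=\sum_iP(hf_i,hf_i)$. As $\sum_iP_h(hf_i,hf_i)=1$, the third rule gives $P_h(f,f')n_h=P(f,f')$. Summing over $f=f'=f_i$, we see that the self-adjoint operator $n_h$ is invertible. Therefore
$$hP(f,f')h^{-1}=P_h(hf,hf')=P(hf,hf')\,n_h^{-1}.$$
Thus $G$ normalizes $\mathcal A$, and the map which sends a character to $(x,y,[\xi])$ is equivariant. We take the image of the spectral measure of $v$. For the last assertion, multiply the given bounded operator on the right by $JD_i$. The product maps $-1\to0$, so $\sum_jq_j(x)q'_j(y)\xi(f'_j)\xi(f_i)=0$ for all $i$, and some $\xi(f_i)$ is non-zero.
\end{proof}

We say that $D_f$ \emph{annihilates $v$ weakly} if $\langle D_fu,v\rangle=0$ for all regular $u$.

\begin{lem}\label{weak}
Suppose that $D_1,\dots,D_s$ annihilate $v=(v_r)$ weakly. Then $(Jv_r)$ also represents $v$, and $D_fJv_r\to0$ whenever $D_f$ annihilates $v$ weakly.
\end{lem}

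\begin{proof}
The sequences $(D_fJv_r)$ are regular, since $D_f:2\to1$. Hence $\langle(1-J)v,v\rangle=\sum_i\langle D_i(D_iJv),v\rangle=0$, which gives $Jv=v$. Then $\lim\|D_fJv_r\|^2=\langle D_f(D_fJv),v\rangle=0$.
\end{proof}

\subsection{Shearing by Dehn twists}

Let $\boO'\subset\boO$ be a Poisson subalgebra, $I=(f_1,\dots,f_s)$ an ideal of $\boO'$, and $Y\subset X$ a Borel set on which $I$ vanishes. Let $\gn$ and $\gm_x$ be the ideals of elements of $\boO'$ which vanish on $Y$ and at $x$ respectively.

\begin{defn}
An element $p\in I$ is a shear if there are $f\in I$ and a power $t$ of a Dehn twist, preserving $\boO'$ and $I$ and fixing $Y$ pointwise, such that
$$tf\equiv f+p\quad\text{and}\quad tp\equiv p\pmod{\gn I}.$$
\end{defn}

In that case $t^kf\equiv f+kp$ for all $k$.

\begin{prop}\label{shear}
Suppose that the shears span $I/\gm_xI$ for every $x\in Y$, and let $v$ be as in Theorem~\ref{principal}. Then $1_Yv$ has a representative $(v'_r)$ such that $L_fv'_r=o(\sqrt\hbar)$ for all $f\in I$. If $\{\boO',I\}\subset I$, one can replace $o(\sqrt\hbar)$ by $o(\hbar)$.
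\end{prop}

\begin{proof}
Choose countably many shears with the same span as all of them. We replace the corresponding maps $t$ by powers which fix $v$, and we let $G$ be the group they generate. Set $D_f=L_f/\sqrt\hbar$ in the first case and $D_f=L_f/\hbar$ in the second.

For $q\in\boO'$ and $f\in I$, formula \eqref{product} shows that $D_{qf}-L_qD_f$ is bounded. Hence $D_f:1\to0$ for all $f\in I$. The commutator $[D_f,D_{f'}]$ is bounded in the first case, and equals $iD_{\{f,f'\}}+O(1)$ in the second. The rest of \eqref{H} is clear. Moreover
\begin{equation}\label{small}
D_{qf}-L_qD_f\quad\text{and}\quad[D_f,L_q]\quad\text{tend to $0$ as operators }1\to0 .
\end{equation}
Indeed, they are $O(\sqrt\hbar)$ in the first case, and constant multiples of $\hbar D_{\{q,f\}}$ up to $O(\hbar)$ in the second.

The vector $v'=1_Yv$ is $G$-invariant. Suppose that its component in $\boH_\infty$ is not zero, and apply Proposition~\ref{measure}. Almost everywhere, $x$ lies in $Y$ and $\xi$ is a non-zero linear form on $I/\gm_xI$. For a shear $p$, the set $\{\xi(p)\ne0\}$ is $t$-invariant, and on this set $t$ translates the function $\xi(f)/\xi(p)$ by $1$. As the measure is finite, the set is null. So $\xi$ vanishes on all shears, a contradiction. Hence $v'\in\boH_0$.

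By \eqref{small} and its dual, $J$ commutes on $\boH$ with $L_q$ for $q\in\boO'$. So $J$ preserves the space $\boH_1$ of vectors of $\boH_0$ killed by $\gn$, and the classes of regular sequences are dense in $\boH_1$. This space is also $G$-stable. Let $u,u'$ be regular, with the class of $u'$ in $\boH_1$. By \eqref{small}, the elements of $\gn I$ do not contribute to the pairing with $t^ku'$, so
$$\langle D_fu,t^ku'\rangle+k\langle D_pu,t^ku'\rangle=\langle D_{t^kf}u,t^ku'\rangle=\langle t^{-k}u,D_fu'\rangle .$$
Hence $\langle D_pu,t^ku'\rangle\to0$ when $k\to\infty$. By density, this holds for all $u'\in\boH_1$. Take $u'=\psi v'$, where $\psi$ is a bounded Borel function. This vector is $t$-invariant, because $t$ fixes $Y$ pointwise. We obtain $\langle D_pu,\psi v'\rangle=0$.

The vectors $\psi v'$ span a copy of $L^2(\mu_{v'})$. For a fixed regular $u$, let $\Theta(f)$ be the projection of $D_fu$ on this space. By \eqref{small}, the map $\Theta:I\to L^2(\mu_{v'})$ is $\boO'$-linear. For almost every $x$, it therefore induces a linear form on $I/\gm_xI$, which vanishes on the shears. So $\Theta=0$, every $D_f$ annihilates $v'$ weakly, and Lemma~\ref{weak} applies.
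\end{proof}

\subsection{The exceptional characters}

Let $v$ be as in Theorem~\ref{principal}, and write $\mu=\mu_v$. In the next two lemmas, $a$ and $b$ meet once and $\boO'=\R[a,b_0,b_1]$. This is the image in $\boO$ of the character ring of the one-holed torus which they fill.

\begin{lem}\label{central}
The central characters have measure zero.
\end{lem}

\begin{proof}
Let $x$ be central, $Y=\{x\}$ and $I=\gm_x$. Any two of the curves $a,b_0,b_1$ meet once, so by \eqref{rec} all brackets of $\boO'$ lie in $I$. The map $t_a^2$ fixes $x$. Let $f=b_0(x)b_1-b_1(x)b_0$, whose differential at $x$ is $\omega_0$. By \eqref{wronski}, $t_a^2f\equiv f+8(a-a(x))$ modulo $I^2$. So $8(a-a(x))$ is a shear, and the same holds with $b_0$ or $b_1$ in place of $a$. Proposition~\ref{shear} gives a representative $u$ of $1_Yv$ with
$$(L_a-a(x))u=o(\hbar),\qquad(L_b-b(x))u=o(\hbar).$$

Decompose $u=\sum_nu^n$ according to the color $n$ of $a$, and set $u^0=u^r=0$. The operator $T_b$ changes $n$ by $\pm1$. Its blocks have norm at most $1$, by the loop case of \eqref{cycle}. As $b(x)=\pm2$, we get
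$$\sum_{n=0}^{r-1}\big(\|u^{n+1}\|-\|u^n\|\big)^2\le\langle(2\mp L_b)u,u\rangle=o(\hbar).$$
Hence $\|u^n\|^2\le\min(n,r-n)\,o(\hbar)$ uniformly in $n$. The colors with $\min(n,r-n)\le\sqrt r$ therefore carry a mass $o(1)$. For the other colors, $|2\cos(\hbar n)-a(x)|\ge\delta\hbar$, so they also carry a mass $o(1)$. Thus $1_Yv=0$.
\end{proof}

We call a curve $\gamma$ \emph{rational} at $x$ if $\theta_\gamma(x)\in\pi\mathbb Q$.

\begin{lem}\label{rational}
At $\mu$-almost every point, no non-separating curve is rational.
\end{lem}

\begin{proof}
We first show that the following hold almost everywhere, for all pairs $a,b$ meeting once.
\begin{enumerate}
\item[(i)] If $a$ and $b$ are rational at $x$, then $b_1(x)=b_{-1}(x)$.
\item[(ii)] If $a$ is rational at $x$ and $b$ is not, then $(t_b^ka)(x)=0$ for all $k$.
\end{enumerate}

Statement (i) is clear if $\varrho_x(a)$ or $\varrho_x(b)$ is central. So fix $\alpha,\beta\in2\cos(\pi\mathbb Q)$ different from $\pm2$, fix a sign, and set
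$$Y=\{a=\alpha,\ b=\beta,\ \pm(b_1-b_{-1})>0\},\qquad I=(a-\alpha,b-\beta).$$
Choose $k>0$ such that $\varrho_x(a)^k=1$ on $Y$. Then $t_a^k$ fixes $Y$ pointwise. By \eqref{rec},
$$b_{\pm k}=\cos(k\theta_a)\,b\pm\frac{\sin(k\theta_a)}{2\sin\theta_a}\,(b_1-b_{-1}).$$
Both coefficients are polynomials in $a$. The first is $1$ modulo $(a-\alpha)^2$, and the second has a simple zero at $\alpha$. So $t_a^k$ preserves $I$, and a non-zero multiple of $(b_1-b_{-1})(a-\alpha)$ is a shear. Exchanging $a$ and $b$, the same holds for $(b_1-b_{-1})(b-\beta)$. Proposition~\ref{shear} gives a representative $u$ of $1_Yv$ such that $(L_a-\alpha)u$ and $(L_b-\beta)u$ are $o(\sqrt\hbar)$. Hence $\langle[L_a,L_b]u,u\rangle=o(\hbar)$. By \eqref{product} and \eqref{rec}, this means that $\int_Y(b_1-b_{-1})\,d\mu=0$, so $\mu(Y)=0$.

For (ii), recall that $\mu$ is invariant under a power of $t_b$. By Poincar\'e recurrence, at almost every point of a level set $\{a=\alpha\}$ the sequence $(t_b^ka)(x)=\mathrm{Re}(\zeta e^{ik\theta_b})$ takes the value $\alpha$ infinitely often. If $b$ is not rational, this forces $\zeta=0$.

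Now let $x$ satisfy (i) and (ii), and suppose that some non-separating curve is rational at $x$. The situation of (ii) cannot occur. Indeed, $a$ and $a'=t_ba$ would be rational curves meeting once. One of the curves $t_a^{\pm1}a'$ is $b$. Their values at $x$ would be equal by (i), and would have sum $a(x)a'(x)=0$. So $b$ would be rational.

The non-separating curves of $\Sigma$, joined when they meet once, form a connected graph. Hence all of them are rational at $x$. By (i) and \eqref{rec}, we have $b_{k+1}=b_{k-1}=ab_k/2$ at $x$ for all $k$, so $(4-a(x)^2)\,b(x)=0$ for all pairs $a,b$. With Lemma~\ref{bad}, this gives $\varrho_x(a)=\pm1$ for every non-separating $a$. Thus $x$ is central, and Lemma~\ref{central} concludes.
\end{proof}

\begin{lem}\label{reducible}
If $g\ge2$, the reducible characters have measure zero.
\end{lem}

\begin{proof}
Let $s_3$ be a curve separating $\Sigma$ into two parts of positive genus. Choose in $\Sigma^\circ$ a pair of pants on each side of it, with further boundary curves $a_1,a_3$ and $a_2,a_4$, all non-separating. Their union is a four-holed sphere $F$. Let $\boO'$ be the image in $\boO$ of its character ring. (If two curves $a_i$ are parallel, this only identifies the corresponding variables.) We recall the structure of this ring, see \cite{Gol,BG}. It is generated by the $a_i$ and by three curves $s_1,s_2,s_3$, with the relation $\Phi=0$, where
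\begin{align*}
\Phi={}&s_1^2+s_2^2+s_3^2+s_1s_2s_3+a_1^2+a_2^2+a_3^2+a_4^2+a_1a_2a_3a_4-4\\
&-(a_1a_2+a_3a_4)s_1-(a_1a_4+a_2a_3)s_2-(a_1a_3+a_2a_4)s_3 .
\end{align*}
Set $\Phi_i=\partial\Phi/\partial s_i$ and $I=(\Phi_1,\Phi_2,\Phi_3)$. The involution $\sigma_i:s_i\mapsto s_i-\Phi_i$ is induced by a reflection of $F$ preserving each boundary curve, and $t_{s_3}=(\sigma_1\sigma_2)^{\pm1}$. For $\{i,j,k\}=\{1,2,3\}$,
$$\sigma_i\Phi_i=-\Phi_i,\qquad\sigma_i\Phi_j=\Phi_j-s_k\Phi_i .$$
The Kauffman relation shows that $\{s_i,s_j\}$ is a constant multiple of $\Phi_k$. The $a_i$ are Poisson central in $\boO'$, so all brackets of $\boO'$ lie in $I$.

At a reducible character, $I$ vanishes and
$$a_3=a_1,\quad a_4=a_2,\quad s_3=2,\quad s_1+s_2=a_1a_2,\quad s_1-s_2=\pm4\sin\theta_{a_1}\sin\theta_{a_2}.$$
Let $Y$ be the set of reducible characters at which $a_1,a_2,s_1$ differ from $\pm2$. These curves are non-separating, so by Lemma~\ref{rational} it is enough to show that $\mu(Y)=0$.

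Set $p=2(\Phi_1-\Phi_2)$. Modulo $\gn I$, the map $\sigma_1\sigma_2$ sends $\Phi_1$ to $\Phi_1+p$ and fixes $p$. Separating twists fix all reducible characters, so $p$ is a shear. The $\sigma_i$ act trivially on $\boO'/I$, and they carry $s_3$ to other separating curves. Hence all images of $p$ under the group they generate are shears. We have
$$p-\sigma_3p=2(s_2-s_1)\Phi_3,\qquad\Phi_3-\sigma_1\Phi_3=s_2\Phi_1,\qquad\Phi_3-\sigma_2\Phi_3=s_1\Phi_2 .$$
Since $s_1\ne s_2$ on $Y$, the shears span $I/\gm_xI$. So $1_Yv$ has a representative $u$ with $L_fu=o(\hbar)$ for all $f\in I$.

Set $Q=4-a_1^2-a_2^2-s_1^2+a_1a_2s_1$, and define $Q'$ in the same way with $a_3,a_4$. One has the polynomial identity (compare \cite{BG})
$$\Phi_2^2+\Phi_3^2-s_1\Phi_2\Phi_3=(4-s_1^2)\Phi+QQ'.$$
Differentiating it with respect to $s_1$, we see that
$$q=(a_1a_2-2s_1)Q'+(a_3a_4-2s_1)Q$$
belongs to $I$. The five curves $a_1,\dots,a_4,s_1$ are disjoint, so $T_q$ is exactly the polynomial $q$ evaluated on their commuting operators.

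Fix $x\in Y$, and a small open neighborhood $O\subset\R^5$ of the values of these curves at $x$. On $O$, both coefficients in $q$ are close to $s_2(x)-s_1(x)\ne0$. At a joint eigenvalue, $Q=16\prod_{i=1}^4\sin(\hbar d_i)$, where the $d_i$ are the four numbers \eqref{adm} for the pair of pants bounded by $a_1,a_2,s_1$. The sum of two of the $\hbar d_i$ is one of the three angles or its supplement. So for eigenvalues in $O$, no $\hbar d_i$ is close to $\pi$ and at most one is close to $0$. As $d_i\ge\frac12$, we get $Q\ge\delta\hbar$. The same holds for $Q'$, and hence for $|q|$.

Since $L_qu=o(\hbar)$, the part of $u$ with joint eigenvalues in $O$ tends to $0$. Thus $x$ has a neighborhood in $Y$ of measure zero.
\end{proof}

\subsection{Proof of Theorem~\ref{principal}}

Let $X^*$ be the set of irreducible characters if $g\ge2$, and of non-central characters if $g=1$. It is a connected symplectic manifold, and we have shown that it carries $\mu$. Let $\gamma$ be one of the curves $\gamma_i$. Where $\gamma\ne\pm2$, its Hamiltonian flow is a reparametrized circle action, and $t_\gamma$ acts on each orbit as the rotation of angle $\theta_\gamma$ \cite[Sections 4 and 5]{GX}. By Lemma~\ref{rational}, this rotation is irrational almost everywhere. As $\mu$ is invariant under a power of $t_\gamma$, it is invariant under the flow.

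The Hamiltonian vector fields of the $\gamma_i$ preserve $\lambda$, and they span the tangent spaces of $X^*$ \cite[Section 3]{GX}. They annihilate the density of $\mu$ with respect to $\lambda$, taken in the sense of distributions. So this density is constant and $\mu=\lambda$. This proves Theorem~\ref{principal} and Theorem A. \qed

\section{Spectral gap}

In this section, $g\ge2$.

\subsection{Commutators with curve operators}

We apply Section~\ref{defect} with $G=\Gamma$, $I=\boO$, $f_i=\gamma_i$ and
$$D_f=(L_f-R_f)/\hbar .$$
Formula \eqref{product} gives
\begin{gather}
D_{ff'}=L_fD_{f'}+R_{f'}D_f-\tfrac{i\hbar}2D_{\{f,f'\}}+O(\hbar),\label{leibniz}\\
[D_f,D_{f'}]=iD_{\{f,f'\}}+O(1),\qquad[D_f,L_q]=iL_{\{f,q\}}+O(\hbar),\label{comm}
\end{gather}
and similarly for $R_q$. The operators $\hbar D_f$ are bounded. By \eqref{kernel}, $D_f$ itself is bounded when $f$ vanishes in $\overline\boO$. As the $\gamma_i$ generate $\overline\boO$, \eqref{leibniz} shows that $D_f:1\to0$ for all $f$. So \eqref{H} holds. Note that $L=R$ on $\boH_0$.

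\begin{prop}\label{diagonal}
Let $v=(v_r)$ be a $\Gamma$-invariant vector such that $\nu_v$ is carried by the diagonal. Then $B_r=Jv_r$ represents $v$, and $\|[T_a,B_r]\|=o(\hbar)$ for every non-separating curve $a$.
\end{prop}

\begin{proof}
\emph{First step: $v\in\boH_0$.} Otherwise, apply Proposition~\ref{measure} to the component of $v$ in $\boH_\infty$. We get an invariant probability measure on pairs $(x,[\xi])$. By \eqref{leibniz}, $\xi$ is a non-zero derivation of $\overline\boO$ at $x$.

Let $a$ and $b$ meet once. On the $t_a$-invariant set $\{\xi(a)\ne0\}$, consider the function $\omega_0(\xi)/\xi(a)$. By \eqref{wronski}, the twist increases it by $b_1(x)^2$. As the measure is finite and invariant, $\xi(a)b_1(x)=0$ almost everywhere. By Lemma~\ref{bad}, almost every pair has the following property: for non-separating $a$, if $\xi(a)\ne0$ then $w_ax=x$ and $\varrho_x(a)=\pm1$.

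Suppose that $x$ is irreducible. The quotient map from $SL(2,\C)^{2g}$ to the character variety of the free group is smooth at $\varrho_x$, so $\xi$ lifts to a tangent vector. The differential of the trace vanishes at $\pm1$, hence $\xi(\gamma_i)=0$ for all $i$.

Suppose that $x=\chi+\chi^{-1}$ is reducible. A non-trivial class $w$ fixing $x$ must equal $\chi^2$. So $\xi$ vanishes on all non-separating curves outside at most one class of $H_1(\Sigma,\Z/2)$. The classes of the $\gamma_i$ are sums of at most three of the $2g\ge4$ basis vectors, and $\Gamma$ is transitive on non-zero classes. Hence for some $h$, all the generators $h\gamma_i$ avoid the exceptional class.

In both cases $\xi=0$, a contradiction.

\emph{Second step: a weighted vanishing.} Let $a$ and $b$ meet once, write $t=t_a$, and set
$$\Omega_k=L_{b_k}D_{b_{k+1}}-L_{b_{k+1}}D_{b_k}=t^k\Omega_0t^{-k},\qquad m_k=\frac1k\sum_{j=1}^kb_j^2 .$$
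Let $u,u'$ be regular. By \eqref{rec} and \eqref{leibniz}, we have in $\boH$
$$(\Omega_j-\Omega_{j-1})u=(L_{b_j}D_{ab_j}-L_{ab_j}D_{b_j})u=L_{b_j}R_{b_j}D_au .$$
Summing over $j$ and pairing with $t^ku'\in\boH_0$, we obtain
$$k\langle D_au,m_kt^ku'\rangle=\langle t^{-k}u,\Omega_0^*u'\rangle-\langle\Omega_0u,t^ku'\rangle .$$
The right hand side is bounded in $k$, because $\Omega_0$ and $\Omega_0^*$ map $1\to0$. So $\langle D_au,m_kt^ku'\rangle\to0$. Since $0\le m_k\le4$ on $X$, this extends to all $u'\in\boH_0$, and in particular to $v$.

As $b_j(x)=\mathrm{Re}(\zeta e^{ij\theta_a})$, the functions $m_k$ converge pointwise to a function $m$, which is positive wherever $b\ne0$. We conclude that $\langle D_au,mv\rangle=0$ for all regular $u$.

\emph{Third step: removing the weight.} Let $K=(D_a+i\kappa)^{-1}$, where $\kappa$ is a real constant. The identity $D_iK=KD_i+K[D_a,D_i]K$ gives
$$\|Ku\|_1\le C|\kappa|^{-1}\big(\|u\|_1+\|Ku\|_1\big).$$
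We fix $\kappa$ large, so that $K$ and $K^*$ map $1\to1$. The bounded operator $E=D_aK=1-i\kappa K$ and its adjoint then preserve $\boH_0$. Applying the second step to $Ku$, we get $E^*mv=0$.

By \eqref{rec}, the bracket $\{a,m_k\}=\pm\frac2k(b_kb_{k+1}-b_0b_1)$ telescopes. By \eqref{comm}, the commutator $[E,m_k]$ has norm $O(1/k)$ on $\boH$. So $m$ commutes with $E$, and $mE^*v=0$. This holds for every $b$. Hence the vector $E^*v\in\boH_0$ is carried by the set $Y_a$ where all curves meeting $a$ once vanish.

We claim that $Y_a$ carries no non-zero vector of $\boH_0$. For a regular $u$ and a polynomial $\psi$, formula \eqref{comm} gives
$$\Big|\int\psi'(b)\{b_1,b\}\,d\mu_u\Big|=\lim\big|\langle[D_{b_1},L_{\psi(b)}]u,u\rangle\big|\le C_u\sup_{[-2,2]}|\psi| .$$
Take $\psi(s)=s(1-s^2/4)^k$. When $k\to\infty$, it tends uniformly to $0$, and its derivative tends boundedly to $1_{\{0\}}$. So the operator $1_{\{b=0\}}\{b_1,b\}$ vanishes on $\boH_0$. The two smoothings of $b\cup b_1$ are $a$ and another curve $a'$. On $Y_a$ we have $a+a'=bb_1=0$. So $\{b_1,b\}=\pm(a-a')=\pm2a$ there, which is not zero by Lemma~\ref{bad}. This proves the claim.

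Thus $E^*v=0$. For regular $u$ we have $D_au=E(D_a+i\kappa)u$, so $D_a$ annihilates $v$ weakly. Lemma~\ref{weak} ends the proof.
\end{proof}

\subsection{Proof of Theorem B}

If the theorem fails, we find a sequence $r\to\infty$ and an invariant unit vector $v\in\boH$, represented by traceless elements, with $\nu_v$ carried by the diagonal. The operator $J$ preserves traceless elements. So Proposition~\ref{diagonal} gives a traceless representative $B$ with $[T_a,B]=o(\hbar)$ for all non-separating $a$.

Choose a trivalent graph of genus $g$ in which every edge lies on a cycle. Attach the $\ell$ legs along one edge $e_0$, which is thus divided into $\ell+1$ segments. All the curves $C_e$ of the corresponding decomposition are non-separating. We write a coloring as $n=(\bar n,j)$. Here $\bar n\in\Z^{3g-3}$ lists the colors of the original edges, using the first segment for $e_0$, and $j_i\in\{-c_i,-c_i+2,\dots,c_i\}$ is the jump of the color at the $i$-th leg.

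Let $U\subset(0,\pi)^{3g-3}$ be the open polytope defined at each vertex by the strict triangle inequalities and by $\theta_1+\theta_2+\theta_3<2\pi$. Let $\Lambda$ be the lattice of integer vectors with even sum at each vertex. When $\hbar\bar n$ stays in a compact subset of $U$ and $r$ is large, $j$ is arbitrary and the only condition on $\bar n$ is to lie in a fixed coset of $\Lambda$. Since every edge lies on a cycle, $\Lambda$ is generated by the vectors $\epsilon\in\{\pm1\}^Z$, where $Z$ runs over the cycles.

Weight each coloring by the squared norm of the corresponding row of $B$. By Theorem~\ref{principal}, the limit distribution of $\hbar\bar n$ is the same as for the identity matrix, so it is uniform on $U$. Choose a compact convex set $U'\subset U$ of relative volume greater than $3/4$. Let $\boN$ be the set of colorings with $\hbar\bar n\in U'$. In the limit, $\boN$ contains more than $3/4$ of the colorings and carries more than $3/4$ of the weight.

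For $n\in\boN$ and $n'\ne n$, some edge satisfies $|\cos\hbar n_e-\cos\hbar n'_e|\ge\delta\hbar$. As $[T_{C_e},B]=o(\hbar)$, the off-diagonal entries in the rows of $\boN$ have total mass $o(1)$. So the diagonal entries $\beta(n)\in\boK_r$ of $B$ satisfy
\begin{equation}\label{mass}
\lim\sum_{n\in\boN}\|\beta(n)\|^2\ge\frac34,\qquad\lim\sum_{n\notin\boN}\|\beta(n)\|^2\le\frac14,\qquad\sum_n\beta(n)=0 .
\end{equation}

Let $\mathcal Z$ be the algebra of sequences $Y\in\End(V_r)$, bounded in operator norm, such that $[Y,B]=o(\hbar)$. It contains $T_a$ for non-separating $a$. It also contains the Lipschitz functions of $T_a$, as one sees entry by entry in an eigenbasis. Let $T_b=\sum T_\epsilon$ be as in \eqref{cycle}, and fix $\epsilon$. For $e\in Z$, consider the operation
$$Y\longmapsto e^{-i\hbar/2}\,t_{C_e}(Y)-Ye^{-i\epsilon_e\hbar n_e},$$
where $n_e$ is seen as a diagonal operator. It kills the components of $T_b$ with sign $-\epsilon_e$ at $e$, and it multiplies the others on the right by $2i\epsilon_e\sin(\hbar n_e)$. Apply these operations for all $e\in Z$, then multiply on the right by $\prod_{e\in Z}\psi(\hbar n_e)$, where $\psi$ is smooth with compact support in $(0,\pi)$. The result is a combination of operators of non-separating curves, multiplied by Lipschitz functions of the $T_{C_e}$. Hence
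$$Y=T_\epsilon\prod_{e\in Z}\psi(\hbar n_e)\sin(\hbar n_e)\ \in\ \mathcal Z .$$
The entry $(n+\epsilon,n)$ of $[Y,B]$ is $\beta(n)-\beta(n+\epsilon)$ times the same entry of $Y$.

Let $\hbar\bar n$ vary in a compact subset of $U$, with $n$ and $n+\epsilon$ both colorings. By \eqref{cycle}, we have $|T_\epsilon(n)|\ge\delta$ if the move $\epsilon$ preserves $j$. We have $|T_\epsilon(n)|\ge\delta\hbar$ if $\epsilon$ changes sign at exactly one leg, that is if it changes exactly one $j_i$, by $\pm2$. Summing over these $n$, we get
\begin{equation}\label{moves}
\Big(\sum_n\|\beta(n+\epsilon)-\beta(n)\|^2\Big)^{1/2}=
\begin{cases}o(1/r)&\text{for moves of the first kind,}\\ o(1)&\text{for moves of the second kind.}\end{cases}
\end{equation}

Two elements $n,n'$ of $\boN$ are joined by $O(1)$ moves of the second kind, followed by $O(r)$ moves of the first kind, along a path which stays at bounded distance from the segment $[\bar n,\bar n']$. The sequence of moves can be chosen to depend only on $(j,j',\bar n'-\bar n)$. By \eqref{moves} and the triangle inequality, the sum of $\|\beta(n)-\beta(n')\|^2$ over the pairs with a given triple is $o(1)$, uniformly in the triple. There are $O(r^{3g-3})=O(|\boN|)$ triples. Therefore
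$$\sum_{n\in\boN}\|\beta(n)\|^2-\frac1{|\boN|}\Big\|\sum_{n\in\boN}\beta(n)\Big\|^2=\frac1{2|\boN|}\sum_{n,n'\in\boN}\|\beta(n)-\beta(n')\|^2\longrightarrow0 .$$
By \eqref{mass}, the first term has limit at least $3/4$. In the second term we can sum over the complement of $\boN$ instead, and the Cauchy--Schwarz inequality bounds its limit by $\frac13\cdot\frac14$. This is a contradiction. \qed

\subsection{Proof of Theorem C}

We begin with a construction which is valid for all $\ell\ge0$. For $r\ge r_0$, only the scalars commute with all curve operators. Indeed, the traceless part $\mathcal C$ of their commutant is $\Gamma$-stable, and Theorem B applies to the canonical invariant vector of $\mathcal C\otimes\overline{\mathcal C}$.

For each non-trivial $w\in H^1(\Sigma,\pm1)$, choose a curve $a$ with $w_a=w$, and let $W_w=(-1)^{n_a}$ be the parity of its color. Set $W_1=\id$. These are unitary involutions, and $W_wT_\gamma W_w=w(\gamma)T_\gamma$ for every curve $\gamma$. This property determines $W_w$ up to sign, so $hW_w=\pm W_{hw}$ for $h\in\Gamma$.

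Let $\mathcal S_r$ be the representation with orthonormal basis $(e_w)$ defined by the same signed permutations, and let $\boW_r\subset\End(V_r)$ be the span of the $W_w$. As $\Gamma$ is finitely generated, there are only finitely many possibilities for $\mathcal S_r$. So a fixed subgroup $\Gamma'$ of finite index acts trivially on all the $\boW_r$.

Now let $\ell\ge1$ and $\boK_r=\C$. We will show that any invariant unit vector $v\in\boH$ has a representative in $\boW_r$. This implies Theorem C. Indeed, the representations of the finite quotient by which $\Gamma$ acts on the $\boW_r$ have a uniform gap, and any finite number of levels only affects the constant.

By Theorem~\ref{principal}, applied to $v$ and to its adjoint, both marginals of $\nu_v$ equal $\lambda$. So $\varrho_x$ and $\varrho_y$ have dense images for $\nu_v$-almost every $(x,y)$.

Set $c=c_1$. For a loop $\alpha$ based at the first marked point and avoiding the others, let $\Pi(\alpha)\in\End(V_r)$ be the operator of the braid which pushes this point along $\alpha$, with some framing. It represents an element of $\Gamma$, so $\Pi(\alpha)v=v\Pi(\alpha)$. We extend $\Pi$ linearly to combinations $z$ of loops. Let $\chi_z\in(\boO\otimes\C)[s]$ be the characteristic polynomial of $\Sym^c\varrho(z)$. We claim that
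\begin{equation}\label{CH}
[\Pi(z),T_f]=O(\hbar),\qquad\chi_z(\Pi(z))=O(\hbar),
\end{equation}
where the coefficients of $\chi_z$ act as curve operators.

A fixed tangle is a product of cups, caps and braids, so its operator is bounded. The Jones--Wenzl idempotents involved are regular at $A=-1$. It is therefore enough to check the two identities in the skein module at $A=-1$. There, crossings can be switched and framings ignored, which gives the first one. For the second, recall that the Temperley--Lieb algebra at $A=-1$ acts faithfully on tensor powers of $\C^2$, and that a strand colored $c$ corresponds to $\Sym^c\C^2$. So the antisymmetrizer of $c+2$ such strands vanishes. Close up $c+1$ of them along $z$. As in the classical derivation of the Cayley--Hamilton identity \cite{Pro}, the result is $\pm(c+1)!\,\chi_z(\Pi(z))$. (A crossing is $(-1)^c$ times the flip and a closed strand is $(-1)^c$ times the trace; these signs combine into a global one.) This proves \eqref{CH}.

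Left multiplication by $\Pi(z)$ commutes on $\boH$ with $L$ and $R$, and its powers agree on $v$ with those of right multiplication. So, on $v$, it is a common root of the two polynomials obtained from $\chi_z$ by letting the coefficients act through $L$ and through $R$. Their resultant therefore kills $v$. Hence, for $(x,y)$ in the support of $\nu_v$, the matrices $\Sym^c\varrho_x(z)$ and $\Sym^c\varrho_y(z)$ have a common eigenvalue for every $z$.

When $\varrho_x$ and $\varrho_y$ have dense images, these two representations are irreducible. They must be isomorphic: otherwise, by the density theorem, some $z$ would act as $1$ in the first and as $0$ in the second. The isomorphism induces an automorphism of $SO(3)$, which is inner. Thus $y=wx$ for some $w\in H^1(\Sigma,\pm1)$, and $w$ is unique because the image of $\varrho_x$ is dense.

We can now write $v=\sum_wv_w$, where $v_w$ is carried by the graph of $w$, and $hv_w=v_{hw}$. The vector $\sum_wW_wv_w\otimes e_w$ belongs to the ultraproduct of the spaces $\End(V_r)\otimes\mathcal S_r$. It is invariant and carried by the diagonal. By Theorem B, its traceless part vanishes. So each $v_w$ is represented by multiples of $W_w$, as we wanted. \qed

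\subsection{Failure of strong convergence}

One might hope to strengthen the Fell convergence of \cite{MN} into strong convergence, that is convergence of the norms of all elements of $\C[\Gamma]$. The Corollary shows that this fails along every subsequence.

\begin{prop}\label{notstrong}
Let $g\ge2$ and $\ell=0$. There is $z\in\C[\Gamma]$ whose norm is at most $1/2$ on $L^2(X)$, and at least $1$ on $\End(V_r)$ for all large $r$.
\end{prop}

\begin{proof}
Let $\Gamma'$ be as above, and let $M$ be the average of $\frac14(2+h+h^{-1})$ over a finite generating set of $\Gamma'$. By the Corollary, $M$ has norm less than $1$ on $L^2_0(X)$. Choose $h\in\Gamma$ and $w$ with $hw\ne w$, and set $z=(1-h)M^k$. For $k$ large, its norm on $L^2(X)$ is at most $1/2$.

On the other hand, $zW_w=W_w\pm W_{hw}$. By \eqref{MN}, the spectral measure of $W_w/\sqrt{\dim V_r}$ is the image of $\lambda$ on the graph of $w$. These measures are mutually singular for distinct $w$, so the corresponding vectors of $\boH$ are orthogonal. Hence $\|zW_w\|/\|W_w\|$ tends to $\sqrt2$.
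\end{proof}

\end{document}
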